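\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\br}{\mathbb R}
\newcommand{\bc}{\mathbb C}
\newcommand{\be}{\mathbb E}
\newcommand{\bp}{\mathbb P}
\newcommand{\Fock}{\mathcal F}
\newcommand{\Gil}{\mathcal G}
\newcommand{\Chaos}{\mathcal C}
\newcommand{\Lind}{\mathcal L}
\newcommand{\ot}{\otimes}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{propn}{Proposition}[section]
\newtheorem{thm}[propn]{Theorem}
\newtheorem{lemma}[propn]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[propn]{Definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Az\'ema cocycles and chaotic representation]
{Completely positive Az\'ema cocycles and the chaotic representation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

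\begin{abstract}
The Az\'ema martingale with parameter $\beta$ is shown to have the chaotic
representation property if and only if $\beta\leq 0$. This settles a problem
left open by \'Emery in 1989. Equivalently, the completely positive quantum
stochastic cocycle associated with the Az\'ema quantum L\'evy process is
*-homomorphic for exactly these parameters. For $\beta>0$ and starting point
$x$, chaotic representation holds up to time $\beta x^2/2$ and no longer.
\end{abstract}

\maketitle

Every quantum L\'evy process on a *-bialgebra can be realised on a symmetric
Fock space, as a quantum stochastic convolution cocycle (\cite{Sch2},
\cite{LS1}). The resulting operators are in general unbounded, and are
multiplicative only on a dense domain. The analytic theory, in which cocycles
act on $C^*$-algebras, is well understood for bounded stochastic generators.
There the *-homomorphic cocycles are singled out among the completely positive
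ones by algebraic structure relations (\cite{LiW}, \cite{LS2}), and Skalski's
dilation theorem exhibits the completely positive, contractive convolution
cocycles on a $C^*$-bialgebra as compressions of *-homomorphic ones
(\cite{Ska}). It is natural to ask whether multiplicativity survives when one
passes from an algebraic quantum L\'evy process to bounded functions of its
components. For one of the basic examples of the theory this question is a
long-standing problem of classical probability.

The example is the family of \emph{Az\'ema martingales}, introduced by \'Emery
(\cite{Em1}) as the solutions of the structure equation
\[
d[X]_t = dt+\beta X_{t-}\,dX_t,\qquad X_0=x .
\]
The value $\beta=0$ gives Brownian motion, and $\beta=-1$ gives the martingale
studied in \cite{AzY}. Parthasarathy described these processes by quantum
stochastic differential equations (\cite{Par}), and Sch\"urmann recognised them
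as components of quantum L\'evy processes (\cite{Sch1}). Iterated integrals with
respect to $X$ embed Fock space isometrically in the $L^2$-space of $X$, and $X$
has the \emph{chaotic representation property} if this embedding is onto.
\'Emery proved the property for $-2\leq\beta\leq0$, and left the other parameters
open. Later work enlarged the class of martingales known to have the property
(\cite{Em2}, \cite{AtB}). To our knowledge, however, for the martingale started
at the origin the question has not been decided for any $\beta$ outside
$[-2,0]$.

Here we answer it for all parameters, starting points and time horizons:
\emph{chaotic representation holds on $[0,T]$ if and only if}
\[
\beta\leq 0\qquad\text{or}\qquad T\leq \tfrac12\beta x^2
\]
(Theorem~\ref{main}). Compressing bounded functions of $X$ to Fock space always
gives a unital, completely positive cocycle whose generator obeys the structure
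relations. It follows that this cocycle is *-homomorphic exactly when
$\beta\leq0$.

For $-2\leq\beta<0$ the martingale is bounded on bounded time intervals, so
polynomials are dense, and this is the basis of \'Emery's proof. Outside
$[-2,0]$ the moment of order $2n$ grows roughly like $|1+\beta|^{n^2}$. Criteria
of Carleman type are then unavailable, and this growth does not distinguish
$\beta<-2$ from $\beta>0$. We study instead how the chaos expansion of $f(X_t)$,
viewed as a vector in one fixed Fock space, depends on the starting point $x$.
For $\beta<-2$ it is a Lipschitz function of $\log|x|$, and Wiener's Tauberian
theorem shows that no norm is lost at $x=0$. For $\beta>0$ its Fourier spectrum
in $x$ can only move upwards in time. Each frequency cut-off then gives a
completely positive semigroup with bounded generator, and these semigroups show
that norm escapes to infinite frequency. The Lipschitz bound and the spectral
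property are both read off from quantum random walks on the Az\'ema bialgebra.

Several ingredients are borrowed. The discrete approximation goes back to
\cite{Mey}, and its bialgebraic form to \cite{FrS}. Detecting a failure of
isometry through loss of mass in a completely positive semigroup is a familiar
idea (see \cite{Fag}). The case where $X$ stays away from the origin
(Proposition~\ref{away}) is elementary and no novelty is claimed for it; compare
\cite{Em2}.

The paper is organised as follows. The first section collects the facts about
Az\'ema martingales that we use. The second introduces the completely positive
cocycle and the approximating random walks. Parameters $\beta<-2$ are treated in
the third section and positive parameters in the fourth. The fifth section
contains the classification theorem.

\section{Preliminaries}

This section fixes notation and recalls known results. We write QS for
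\emph{quantum stochastic}, CP for \emph{completely positive} and CRP for
\emph{chaotic representation property}.

\subsection*{Notation}
Function spaces are complex, and inner products are linear on the right. Until
the last section $\beta$ is a nonzero real number, and
\[ q:=1+\beta. \]
The space of $C^2$-functions on $\br$ which are bounded together with their
first two derivatives is denoted $C_b^2$. For $f\in C^2(\br)$ put
\[
Df(x)=\int_0^1 f'(x+r\beta x)\,dr,\qquad
Af(x)=\int_0^1(1-r)f''(x+r\beta x)\,dr .
\]
For $x\neq0$ this means that
\begin{equation}\label{DA}
Df(x)=\frac{f(qx)-f(x)}{\beta x},\qquad
Af(x)=\frac{f(qx)-f(x)-\beta xf'(x)}{\beta^2x^2}.
\end{equation}
If $J$ is a finite family of pairwise disjoint intervals $]s_j,t_j]\subset\br_+$
and $Y$ is a process, we write
\[ Y_J:=\prod\nolimits_j (Y_{t_j}-Y_{s_j}), \]
the empty product being $1$.

\subsection*{Fock space}
The symmetric Fock space $\Fock$ over $L^2(\br_+)$ is identified with the
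$L^2$-space of a standard Brownian motion $B$. The vacuum $\Omega$ is the
constant $1$, and exponential vectors are written $\ve(c)$. Let $\Fock_t$ be the
subspace of functionals of $B|_{[0,t]}$. The vectors $B_J$ are total in $\Fock$,
and those whose endpoints lie in a given dense subset of $[0,t]$ are total in
$\Fock_t$. Replacing $B$ by $B_{s+\cdot}-B_s$ defines a strongly continuous
semigroup of isometries $(\theta_s)_{s\geq0}$ of $\Fock$, and
$Z\ot W\mapsto Z\,\theta_sW$ is a unitary from $\Fock_s\ot\Fock$ onto $\Fock$.

\subsection*{Az\'ema martingales}
An \emph{Az\'ema martingale} with parameter $\beta$, started at $x\in\br$, is a
real c\`adl\`ag martingale $X$ with $X_0=x$ and
\begin{equation}\label{struct}
[X]_t=t+\beta\int_0^tX_{s-}\,dX_s,\qquad t\geq0 .
\end{equation}
It is square-integrable, with $\la X\ra_t=t$. We rely on the following theorem.

\begin{thm}[\cite{Em1}, \cite{Mey}, \cite{Pha}]\label{known}
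For each $x\in\br$ there is an Az\'ema martingale with parameter $\beta$ started
at $x$, and its law $\bp_x$ on Skorokhod space is unique. The family $(\bp_x)$ is
strong Markov. Each $F\in L^2(\bp_x)$ has a predictable representation
$F=\be_x[F]+\int_0^\infty H_s\,dX_s$.
\end{thm}

From now on $X$ is the coordinate process and $(\Gil_t)$ is the usual
augmentation of its filtration. By predictable representation, square-integrable
martingales are continuous in $L^2$. So, up to null sets, $\Gil_T$ is generated
by the variables $X_t$ with $0<t<T$. Uniqueness gives the \emph{scaling
property}: for real $\lambda\neq0$, the law of
$(\lambda X_{t/\lambda^2})_{t\geq 0}$ under $\bp_x$ is $\bp_{\lambda x}$.

Integration by parts shows that \eqref{struct} is equivalent to
\begin{equation}\label{path}
(\beta+2)[X]_t=2t+\beta(X_t^2-X_0^2).
\end{equation}
In particular
\begin{equation}\label{lower}
X_t^2\geq x^2-2t/\beta\qquad\text{if $\beta>0$ or $\beta<-2$.}
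\end{equation}
By \eqref{struct}, each jump takes $X_{t-}$ to $qX_{t-}$. Also $\int X_-\,dX$ has
finite variation, so the continuous part of $d[X]$ is carried by $\{X_-=0\}$.
It\^o's formula for $f\in C^2(\br)$ therefore reads
$df(X)=f'(X_-)\,dX+Af(X_-)\,d[X]$. Substituting \eqref{struct} gives \'Emery's
formula
\begin{equation}\label{ito}
f(X_t)=f(x)+\int_0^tAf(X_s)\,ds+\int_0^tDf(X_{s-})\,dX_s .
\end{equation}

\subsection*{Chaos expansions}
Since $\la X\ra_t=t$, replacing $B$ by $X$ in iterated integrals defines an
isometry
\[ I_x:\Fock\to L^2(\bp_x),\qquad I_xB_J=X_J \]
(see \cite{Em1}). Its range $\Chaos^x$ is the \emph{chaos space}, and
$\Pi_x:=I_xI_x^*$ is the projection onto it.

\begin{defn}
Let $0<T\leq\infty$. We say that $\bp_x$ has the \emph{CRP on $[0,T]$} if
$L^2(\Gil_T,\bp_x)\subset\Chaos^x$. For $T=\infty$ we simply say that $\bp_x$
has the CRP.
\end{defn}

The isometry $I_x$ intertwines the conditional expectations at each time, and
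$I_x\int Z_s\,dB_s=\int I_xZ_s\,dX_s$ for adapted square-integrable $Z$. Both
facts are checked on the vectors $B_J$. Pairing with an arbitrary vector
$c\Omega+\int Z_s\,dB_s$ of $\Fock$ then gives, for square-integrable
predictable $H$,
\begin{equation}\label{inter}
I_x^*\int H_s\,dX_s=\int I_x^*H_s\,dB_s,\qquad
\Pi_x\int H_s\,dX_s=\int \Pi_xH_s\,dX_s .
\end{equation}
Our main object is the chaos expansion of a function of one position:
\[ V_t^xf:=I_x^*f(X_t)\in\Fock_t,\qquad f \text{ bounded and Borel}. \]
Thus $\|V^x_tf\|^2\leq\be_x|f(X_t)|^2$, with equality exactly when
$f(X_t)\in\Chaos^x$.

For $Z\in\Fock_s$ we have
\begin{equation}\label{factor}
I_x(Z\,\theta_sB_J)=(I_xZ)\,X_{s+J}.
\end{equation}
The Markov property therefore gives, for $Z\in\Fock_s$, $W\in\Fock$ and each
bounded Borel function $G$ on path space,
\begin{equation}\label{markov}
\big\la Z\,\theta_sW,\,I_x^*G(X_{s+\cdot})\big\ra=\la Z,V_s^xg\ra,
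\quad\text{where } g(y)=\la W,I_y^*G\ra .
\end{equation}

\section{The Az\'ema cocycle and its random walks}

In this section we relate the CRP to multiplicativity of a CP cocycle, and then
approximate the vectors $V^x_tf$ by finite-dimensional ones.

The \emph{Az\'ema bialgebra} $\mathsf B$ is the unital *-algebra freely generated
by selfadjoint elements $\mathsf a$ and $\mathsf b$, with
\[
\Delta\mathsf a=\mathsf a\ot\mathsf a,\quad
\Delta\mathsf b=\mathsf b\ot\mathsf a+1\ot\mathsf b,\quad
\epsilon(\mathsf a)=1,\quad\epsilon(\mathsf b)=0 .
\]
In the description coming from \cite{Par} and \cite{Sch1}, multiplication by
$X_t$ corresponds to $l_t(x\mathsf a+\mathsf b)$ for a QS convolution cocycle $l$
on $\mathsf B$. We shall not use these unbounded operators, only their bounded
and discrete counterparts.

\subsection*{The completely positive cocycle}
For a bounded Borel function $f$ on $\br$ define
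\[ k_t^x(f):=I_x^*\,f(X_t)\,I_x\in B(\Fock), \]
where $f(X_t)$ acts by multiplication. Each $k^x_t$ is unital and CP, and
$k^x_t(f)\Omega=V_t^xf$. We call $k$ the \emph{Az\'ema cocycle}. For
$f\in C_b^2$ put
\[
\phi(f)=\begin{bmatrix}Af&Df\\ Df&f(q\,\cdot)-f\end{bmatrix}.
\]
It is immediate from \eqref{DA} that $\phi$ is *-preserving and satisfies the
structure relations
\begin{equation}\label{relations}
\phi(fg)=\phi(f)g+f\phi(g)+\phi(f)\Delta^{QS}\phi(g),\qquad
\Delta^{QS}:=\begin{bmatrix}0&0\\0&1\end{bmatrix}.
\end{equation}
Parts (a) and (b) below say that $k$ is a standard QS cocycle on the
$C^*$-algebra of bounded Borel functions, and that on $C^2_b$ it weakly satisfies
the QS differential equation with coefficient $\phi$.

\begin{propn}\label{cocycle}
Let $x\in\br$.

{\rm (a)} For $Z,Z'\in\Fock_s$ and $W,W'\in\Fock$,
\[
\la Z\,\theta_sW,\,k^x_{s+t}(f)\,Z'\theta_sW'\ra=\la Z,k_s^x(g)Z'\ra,
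\quad\text{where } g(y)=\la W,k_t^y(f)W'\ra .
\]

{\rm (b)} For $f\in C_b^2$ and compactly supported step functions $c,d$, with
$\hat c=\binom1c$,
\[
\big\la\ve(c),(k^x_t(f)-f(x))\ve(d)\big\ra=\int_0^t\big\la\ve(c),
k_s^x\big(\la\hat c(s),\phi(f)\hat d(s)\ra\big)\ve(d)\big\ra\,ds .
\]

{\rm (c)} The maps $k_t^x$ are *-homomorphisms for all finite $t\leq T$ if and
only if $\bp_x$ has the CRP on $[0,T]$.
\end{propn}

\begin{proof}
(a) For $W$ and $W'$ of the form $B_J$ this is \eqref{factor} combined with the
Markov property. The general case follows by linearity and continuity.

(b) The vector $I_x\ve(c)$ is the terminal value of the square-integrable
martingale $E^c=1+\int cE^c_-\,dX$. With $U=\overline{E^c}E^d$ we have
\[
\la\ve(c),k^x_t(f)\ve(d)\ra=\be_x[U_tf(X_t)]\exp\int_t^\infty\bar cd,
\]
and $dU=U_-\big(\bar cd\,dt+(\bar c+d+\bar cd\,\beta X_-)\,dX\big)$. By
\eqref{ito} the drift of $Uf(X)$ is
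\[ U\big(Af+(\bar c+d)Df+\bar cd\,f(q\,\cdot)\big)(X)\,dt. \]
As $\sup_t|U_t|$ is integrable, the local martingale part is a martingale. Taking
expectations gives the formula.

(c) The compression $k_t^x$ is multiplicative exactly when $\Chaos^x$ is
invariant under all the operators $f(X_t)$. If this holds for all $t\leq T$, then
$\Chaos^x$ contains every product $f_1(X_{t_1})\cdots f_n(X_{t_n})$ with
$t_j\leq T$, and hence contains $L^2(\Gil_T)$. Conversely, the CRP on $[0,T]$
gives $I_x\Fock_t=L^2(\Gil_t)$ for $t\leq T$. By \eqref{factor}, $\Chaos^x$ is
then the closed span of the variables $FX_{t+J}$ with $F\in L^2(\Gil_t)$, and
this span is invariant under $f(X_t)$.
\end{proof}

\subsection*{Quantum random walks}
For $h>0$ let $\rho_h$ be the representation of $\mathsf B$ on $\bc^2$, with
basis $e_0,e_1$, given by
\[
\rho_h(\mathsf a)=Y:=\begin{bmatrix}1&0\\0&q\end{bmatrix},\qquad
\rho_h(\mathsf b)=\begin{bmatrix}0&\sqrt h\\ \sqrt h&0\end{bmatrix}.
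\]
Its convolution powers give selfadjoint matrices
$M_n(x):=\rho_h^{\star n}(x\mathsf a+\mathsf b)$ on $(\bc^2)^{\ot n}$. They
satisfy $M_0(x)=x$ and
\begin{equation}\label{Mn}
M_n(x)=xY^{\ot n}+M_n(0),\qquad
M_{n+1}(x)=M_1(x)\ot Y^{\ot n}+I\ot M_n(0).
\end{equation}
The matrix $M_1(x)$ has two distinct eigenvalues $x_0,x_1$, and the numbers
$\delta_j=x_j-x$ are the roots of
\begin{equation}\label{discstruct}
\delta^2=h+\beta x\delta .
\end{equation}
If $P_0,P_1$ are the spectral projections, then \eqref{Mn} gives
$M_{n+1}(x)=\sum_jP_j\ot M_n(x_j)$. So for a function $f$ on $\br$ the vectors
\[ u_n^h(x):=f(M_n(x))\,e_0^{\ot n} \]
satisfy $\|u_n^h(x)\|\leq\|f\|_\infty$ and
\begin{equation}\label{rec}
u^h_0(x)=f(x),\qquad u^h_{n+1}(x)=\sum_{j=0,1}P_je_0\ot u^h_n(x_j).
\end{equation}
Here $P_je_0=p_j(e_0+h^{-1/2}\delta_je_1)$ with $p_j=\|P_je_0\|^2$. It follows
that $\sum p_j=1$, $\sum p_j\delta_j=0$ and $\sum p_j\delta_j^2=h$. Let $(S_n)$
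be the Markov chain which moves from $x$ to $x_j$ with probability $p_j$.
Iterating \eqref{rec} gives, for $S_0=x$,
\begin{equation}\label{discchaos}
u_n^h(x)=\be\Big[f(S_n)\bigotimes_{m=1}^n
\big(e_0+h^{-1/2}(S_m-S_{m-1})e_1\big)\Big].
\end{equation}
We regard $(\bc^2)^{\ot n}$ as a subspace of $\Fock_{nh}$ through the isometry
\[
e_{i_1}\ot\cdots\ot e_{i_n}\mapsto
\prod_{m:\,i_m=1}h^{-1/2}(B_{mh}-B_{(m-1)h}).
\]

\begin{propn}\label{approx}
Let $f$ be bounded and continuous, and let $t>0$.

{\rm (a)} For each $x\in\br$, $u_n^{t/n}(x)\to V_t^xf$ weakly in $\Fock$ as
$n\to\infty$ through the powers of $2$.

{\rm (b)} The vector $V_t^xf$, and the law of $X_t$ under $\bp_x$, are weakly
continuous in $x$.
\end{propn}

\begin{proof}
For (a) let $X^n_s=S_{\lfloor s/h\rfloor}$, with $h=t/n$ and $S_0=x$. For (b) let
$X^n$ have law $\bp_{y_n}$, where $y_n\to x$. In both cases $X^n$ is a
square-integrable martingale, and $\la X^n\ra_s$ is deterministic and tends to
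$s$ uniformly. By \eqref{discstruct} or \eqref{path},
\[
(\beta+2)[X^n]_s=2\la X^n\ra_s+\beta\big((X^n_s)^2-(X_0^n)^2\big).
\]
The convergence of the angle brackets makes the sequence tight in Skorokhod space
(\cite{JaS}, Theorem VI.4.13). Its limit points are martingales, by uniform
integrability. Doob's inequality bounds the expectation of the largest jump of
$X^n$ on each bounded interval, uniformly in $n$. Under this condition the
quadratic variations converge jointly with the processes along every convergent
subsequence (\cite{JaS}, Theorem VI.6.26 and Corollary VI.6.30). So every limit
point satisfies \eqref{path}, and Theorem~\ref{known} shows that $X^n$ converges
in law to $\bp_x$. The limit has no fixed discontinuities, so all
finite-dimensional distributions converge.

Let $J$ have its endpoints among the dyadic multiples of $t$ in $[0,t]$. For
large $n$ we have $\be[(X^n_J)^2]=\|B_J\|^2$. By uniform integrability,
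\[
\be[X^n_Jf(X_t^n)]\to\be_x[X_Jf(X_t)]=\la B_J,V_t^xf\ra .
\]
In case (a) the left side is eventually $\la B_J,u^{t/n}_n(x)\ra$, by
\eqref{discchaos}. In case (b) it is $\la B_J,V_t^{y_n}f\ra$. These $B_J$ are
total in $\Fock_t$ and the sequences of vectors are bounded, so the result
follows.
\end{proof}

\section{Chaotic representation for $\beta<-2$}

This section establishes the positive half of the classification. We begin with
the elementary case, in which $\beta$ is any nonzero number.

\begin{propn}\label{away}
Let $a>0$ and $T<\infty$. Suppose that $\bp_x$-almost surely $|X_t|\geq a$ for
all $t\leq T$. Then $\bp_x$ has the CRP on $[0,T]$. Moreover, with positive
probability $[X]_T=0$.
\end{propn}

\begin{proof}
On $[0,T]$ the process $[X]$ has no continuous part, so
$N=\int(\beta X_-)^{-2}\,d[X]$ counts the jumps of $X$. By \eqref{struct} it has
intensity $(\beta X_-)^{-2}$, which is strictly positive and at most
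$(\beta a)^{-2}$. Hence $\bp_x(N_T=0)\geq\exp(-T(\beta a)^{-2})$, which proves
the last statement.

Let $t\leq T$ and let $F$ be $\Gil_t$-measurable with $|F|\leq1$. Write
$F=\be_x[F]+\int_0^tH_s\,dX_s$. The martingale $\be_x[F|\Gil_s]$ has jumps of
modulus at most $2$, so $dN$ does not charge the predictable set
$\{|\beta X_-H|>2\}$. As the intensity is positive, $|H|\leq C:=2/|\beta a|$
almost everywhere. Let $\eta(t)\leq1$ be the supremum of $\|(1-\Pi_x)F\|^2$ over
all such $F$. It is nondecreasing in $t$. By \eqref{inter},
\[
\|(1-\Pi_x)F\|^2=\int_0^t\|(1-\Pi_x)H_s\|^2\,ds\leq C^2\int_0^t\eta(s)\,ds .
\]
Gronwall's lemma gives $\eta=0$.
\end{proof}

For the rest of the section $\beta<-2$, so that $q<-1$. By \eqref{lower} and
Proposition~\ref{away}, $\bp_x$ has the CRP whenever $x\neq0$. To reach $x=0$ we
upgrade the weak continuity of $x\mapsto V_t^xf$ to norm continuity. The key fact
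is the following estimate, whose constant does not deteriorate near the origin.

\begin{lemma}\label{lip}
Let $f\in C^1(\br)$ satisfy $|f(x)|\leq1$ and $|xf'(x)|\leq20$ for all $x$. Then,
for $t>0$ and $xy>0$,
\[ \|V_t^xf-V_t^yf\|\leq20\,|\log(x/y)| . \]
\end{lemma}

\begin{proof}
Put $C=20$, fix $h>0$ and write $u_n=u_n^h$. We show by induction that $u_n$ is
$C^1$ away from $0$, with
\begin{equation}\label{claim}
\|xu_n'(x)\|\leq C,\qquad x\neq0 .
\end{equation}
The lemma then follows from Proposition~\ref{approx}(a) and weak lower
semicontinuity of the norm. For $n=0$, \eqref{claim} is the hypothesis.

For $x\neq0$ define $\alpha=\alpha(x)\in\,]-\pi/4,\pi/4[$ by
$\tan2\alpha=2\sqrt h/(|\beta|x)$, and put $c=\cos\alpha$, $s=\sin\alpha$. The
vectors $w_0=ce_0+se_1$ and $w_1=-se_0+ce_1$ are orthonormal eigenvectors of
$M_1(x)$, with eigenvalues
\[ x_0=x+\sqrt h\tan\alpha,\qquad x_1=qx-\sqrt h\tan\alpha . \]
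Their derivatives in $x$ are $x_j'=\la w_j,Yw_j\ra$. Hence
\[ |x_0'|=|c^2+qs^2|\leq c^2+|\beta|s^2,\qquad |x_1'|=|s^2+qc^2|\leq|q| . \]
Since $\alpha$ has the sign of $x$ and $q<0$, we have $|x_1|\geq|qx|$ and
\[
\frac{x_0}{x}=1+\frac{|\beta|}2\tan2\alpha\tan\alpha
\geq 1+|\beta|\tan^2\alpha=\frac{c^2+|\beta|s^2}{c^2}.
\]
Also $x\alpha'=-sc\cos2\alpha$. Altogether
\begin{equation}\label{three}
|xx_0'/x_0|\leq c^2,\qquad|xx_1'/x_1|\leq1,\qquad|x\alpha'|\leq|s| .
\end{equation}

The recursion \eqref{rec} reads
$u_{n+1}(x)=cw_0\ot u_n(x_0)-sw_1\ot u_n(x_1)$. Put $v=u_n(x_0)-u_n(x_1)$, so
that $\|v\|\leq2$. Differentiation gives
\[
u_{n+1}'(x)=w_0\ot\big(cx_0'u_n'(x_0)-s\alpha'v\big)
+w_1\ot\big(c\alpha'v-sx_1'u_n'(x_1)\big).
\]
By \eqref{three} and the inductive hypothesis,
\begin{align*}
\|xu'_{n+1}(x)\|^2&\leq(c^2C+2s^2)^2+s^2(C+2)^2\\
&\leq(c^4+s^2)C^2+8s^2(C+1).
\end{align*}
Now $c^4+s^2=1-c^2s^2\leq1-s^2/2$ and $C^2/2\geq8(C+1)$. So the right side is at
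most $C^2$, and the induction is complete.
\end{proof}

Next we show that certain averages of $V_t^xf$ do converge in norm. By
\eqref{lower}, $X_t^2\geq2t/|\beta|$ under $\bp_0$. We may therefore define
finite real measures on the multiplicative group $\br^\times=\br\setminus\{0\}$ by
\[
\nu_0=\bp_0(X_1\in\cdot\,),\qquad
\nu_r=\be_0[X_r\,;X_1\in\cdot\,],\quad 0<r\leq1 .
\]

\begin{lemma}\label{average}
Let $f$ be bounded and continuous, $t>0$ and $r\in[0,1]$. Then
\[
\Big\|\int\big(V_t^{\lambda y}f-V_t^0f\big)\,\nu_r(dy)\Big\|\to0
\qquad\text{as $\lambda\to0$ in $\br^\times$.}
\]
\end{lemma}

\begin{proof}
Put $s=\lambda^2$. Let $Z=\Omega$ if $r=0$, and $Z=\lambda^{-1}B_{rs}$ otherwise.
Define a contraction $E$ on $\Fock$ by $EW=Z\,\theta_sW$. Then
$E^*\theta_s=\la Z,\Omega\ra I=\nu_r(\br^\times)I$. Under $\bp_0$ the pair
$(X_{rs},X_s)$ has the law of $(\lambda X_r,\lambda X_1)$. So \eqref{markov},
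with $G=f(X_t)$, gives
\[
E^*V^0_{s+t}f=\be_0\big[(I_0Z)\,V_t^{X_s}f\big]=\int V_t^{\lambda y}f\,\nu_r(dy).
\]
The integral in the statement therefore equals
$E^*(V^0_{s+t}f-\theta_sV_t^0f)$. Both $V^0_{s+t}f$ and $\theta_sV^0_tf$ tend to
$V_t^0f$ in norm as $s\to0$.
\end{proof}

\begin{lemma}\label{hull}
For each continuous unitary character $\kappa$ of $\br^\times$ there is
$r\in[0,1]$ such that $\int\kappa\,d\nu_r\neq0$.
\end{lemma}

\begin{proof}
We work under $\bp_0$. After time $1/2$ both $X$ and $qX$ stay outside a fixed
neighbourhood of $0$. By \eqref{DA}, formula \eqref{ito} may thus be used on
$[1/2,\infty[$ for functions which are $C^2$ only on $\br^\times$.

For $\re z\leq1$ put
\[ m(z)=\be_0|X_1|^z,\qquad \psi(z)=\beta^{-2}\big(|q|^z-1+|\beta|z\big). \]
Then $A|x|^z=\psi(z)|x|^{z-2}$ and $\be_0|X_t|^z=t^{z/2}m(z)$. Taking expectations
in \eqref{ito} and differentiating at $t=1$ gives
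\begin{equation}\label{mellin}
z\,m(z)=2\psi(z)\,m(z-2).
\end{equation}

We claim that $m(z)\neq0$ when $\re z\leq0$. In this half-plane both $|q|^z-1$
and $|\beta|z$ have nonpositive real part. So $\psi(z)=0$ forces $\re z=0$ and
$|q|^z=1$, and then $z=0$. If $m(z)=0$, then $z\neq0$, and \eqref{mellin} yields
$m(z-2n)=0$ for all $n\geq0$. Thus $|X_1|^z$ annihilates all polynomials in the
bounded variable $X_1^{-2}$. This contradicts the Weierstrass theorem, because
$|X_1|^z$ is a nonvanishing function of $X_1^{-2}$.

The claim settles the even characters $\kappa(y)=|y|^{i\omega}$, with $r=0$. Let
now $\kappa(y)=\operatorname{sgn}(y)|y|^{i\omega}$, and suppose that
$\be_0[X_r\kappa(X_1)]=0$ for all $r\in\,]0,1]$. For $r\geq1/2$, \eqref{ito} gives
\[
0=\be_0[(X_1-X_r)\kappa(X_1)]
=\int_r^1\be_0[D\kappa(X_s)]\,ds+O\big((1-r)^{3/2}\big).
\]
Dividing by $1-r$ and letting $r\to1$ we obtain
\[ 0=\be_0[D\kappa(X_1)]=\beta^{-1}(\kappa(q)-1)\,m(i\omega-1). \]
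By the claim $\kappa(q)=1$, that is $|q|^{i\omega}=-1$. Hence $\omega\neq0$ and
$\im\psi(1+i\omega)=\omega/|\beta|\neq0$. Now \eqref{mellin} and the claim show
that $\be_0[X_1\kappa(X_1)]=m(1+i\omega)$ is nonzero, a contradiction.
\end{proof}

We use Wiener's Tauberian theorem in the following form (\cite{Rud}, Sections 7.1
and 7.2). A closed translation-invariant subspace of the $L^1$-space of a locally
compact abelian group is the whole space, provided that the Fourier transforms of
its elements have no common zero.

\begin{thm}\label{negative}
If $\beta<-2$ then $\bp_x$ has the CRP for every $x\in\br$.
\end{thm}

\begin{proof}
Only $x=0$ remains. Let $t>0$, let $f$ be as in Lemma~\ref{lip} and put
$v(x)=V_t^xf-V_t^0f$. This is a bounded, uniformly continuous function from the
group $\br^\times$ to $\Fock$. Consider
\[
\mathcal I=\Big\{g\in L^1(\br^\times):\ \lim_{\lambda\to0}
\Big\|\int v(\lambda y)g(y)\frac{dy}{|y|}\Big\|=0\Big\}.
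\]
It is a closed translation-invariant subspace. By Lemma~\ref{average} and
dominated convergence it contains $g*\nu_r$ for all $g\in L^1(\br^\times)$ and
$r\in[0,1]$. Lemma~\ref{hull} and Wiener's theorem give
$\mathcal I=L^1(\br^\times)$. Taking for $g$ probability densities concentrated
near $1$, and using uniform continuity, we see that $\|v(\lambda)\|\to0$ as
$\lambda\to0$. The CRP at nonzero starting points and
Proposition~\ref{approx}(b) now yield
\[
\|V_t^0f\|^2=\lim_{x\to0}\|V_t^xf\|^2=\lim_{x\to0}\be_x|f(X_t)|^2
=\be_0|f(X_t)|^2 .
\]
Every compactly supported $C^1$-function is a multiple of such an $f$. By density
the equality $\|V_t^0f\|^2=\be_0|f(X_t)|^2$ holds for all bounded Borel $f$.

Finally let $F=G(X_{s+\cdot})$, where $s>0$ and $G$ is bounded and Borel. Such
variables are dense in $L^2(\bp_0)$. Choose an orthonormal basis $(W_j)$ of
$\Fock$ and put $g_j(y)=\la W_j,I_y^*G\ra$. For $y\neq0$ the CRP gives
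$\sum_j|g_j(y)|^2=\be_y|G|^2$. Since $X_s\neq0$, it follows from \eqref{markov}
that
\[
\|I_0^*F\|^2=\sum_j\|V_s^0g_j\|^2=\be_0\sum_j|g_j(X_s)|^2=\be_0|F|^2 .
\]
Thus $F\in\Chaos^0$.
\end{proof}

\section{Loss of norm for $\beta>0$}

In this section $\beta>0$, so that $q>1$. We exhibit a function $f$ for which the
chaos expansion of $f(X_t)$ decays too fast to account for its norm. Write
\[
\chi_\xi(x)=e^{i\xi x},\qquad
\hat g(\xi)=\int g(x)\chi_\xi(x)\,dx\quad\text{for }g\in L^1(\br).
\]
For bounded continuous $f$ the vector $V_t^xf$ is norm-continuous in $t$ and
weakly continuous in $x$. It is therefore jointly measurable.

\begin{lemma}\label{spectrum}
Let $R>0$ and let $g\in L^1(\br)$ be such that $\hat g$ vanishes on $[R,\infty[$.
Then
\[ \int g(x)\,V_t^x\chi_\xi\,dx=0,\qquad \xi\geq R,\ t\geq0 . \]
\end{lemma}

\begin{proof}
By \eqref{Mn} and the Lie product formula,
\[
e^{i\xi M_n(x)}=\lim_{m\to\infty}
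\big(e^{i\xi xY^{\ot n}/m}\,e^{i\xi M_n(0)/m}\big)^m .
\]
All eigenvalues of $Y^{\ot n}$ are at least $1$. So each entry of the unitary
matrix under the limit is a finite linear combination of functions $\chi_\eta(x)$
with $\eta\geq\xi$, and its integral against $g$ vanishes. By dominated
convergence $\int g(x)e^{i\xi M_n(x)}\,dx=0$. Now apply this matrix to
$e_0^{\ot n}$, and use Proposition~\ref{approx}(a) and dominated convergence once
more.
\end{proof}

For a boundedly supported function $v\in L^2(\br_+)$ put
$f_v=\int v(\xi)\chi_\xi\,d\xi\in C_b^2$. For $\xi>0$ the definitions of $D$ and
$A$ give
\[
D\chi_\xi=\frac i\beta\int_\xi^{q\xi}\chi_\eta\,d\eta,\qquad
A\chi_\xi=-\frac1{\beta^2}\int_\xi^{q\xi}(q\xi-\eta)\chi_\eta\,d\eta .
\]
Hence $Df_v=f_{Lv}$ and $Af_v=f_{Kv}$, where
\[
Lv(\eta)=\frac i\beta\int_{\eta/q}^\eta v(\xi)\,d\xi,\qquad
Kv(\eta)=-\frac1{\beta^2}\int_{\eta/q}^\eta(q\xi-\eta)v(\xi)\,d\xi .
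\]
For $\xi<\eta$ the set $[\xi,q\xi]\cap[\eta,q\eta]$ has length $(q\xi-\eta)^+$.
Expanding $\|Lv\|^2$ therefore gives
\begin{equation}\label{balance}
2\re\la v,Kv\ra+\|Lv\|^2=0 .
\end{equation}

Lemma~\ref{spectrum} allows us to cut $K$ and $L$ off at any frequency without
error. The CP semigroup so obtained loses mass across the cut, and the total loss
cannot exceed the initial mass. This is the content of the next estimate.

\begin{lemma}\label{flux}
Let $R>0$ and let $g$ be a Schwartz function such that $\hat g$ vanishes on
$[0,R/q]\cup[R,\infty[$. Then, for each boundedly supported $v\in L^2(\br_+)$,
\[
\int_0^\infty\Big\|\int g(x)\,V_t^xf_v\,dx\Big\|^2dt\leq C_g\|v\|^2,
\quad\text{where }\ C_g=\frac{\beta^2}{q}\int_{R/q}^R|\hat g'(r)|^2\,dr .
\]
\end{lemma}

\begin{proof}
Put $\Psi_tv=\int g(x)V_t^xf_v\,dx$, so that $\|\Psi_tv\|\leq\|g\|_1\|v\|_1$. Let
$P$ be the projection onto $\mathsf h:=L^2([0,R])$. Lemma~\ref{spectrum} gives
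$\Psi_tv=\Psi_tPv$. We may thus assume that $v\in\mathsf h$, and regard
$(\Psi_t)$ as a bounded family in $B(\mathsf h;\Fock)$. The operators
\[
K_R=PK|_{\mathsf h},\qquad L_R=PL|_{\mathsf h},\qquad Q=(1-P)L|_{\mathsf h}
\]
are bounded. Define $\Lind:B(\mathsf h)\to B(\mathsf h)$ by
\[ \Lind(\Gamma)=K_R^*\Gamma+\Gamma K_R+L_R^*\Gamma L_R . \]
The maps $e^{t\Lind}$ are CP, by the Lie product formula. By \eqref{balance},
\begin{equation}\label{loss}
\Lind(I)=-Q^*Q .
\end{equation}

Apply $I_x^*$ to \eqref{ito} with $f=f_v$, use \eqref{inter} and integrate against
$g$. Since $\Psi_sKv=\Psi_sK_Rv$ and $\Psi_sLv=\Psi_sL_Rv$, we obtain
\[
\Psi_tv=\Psi_0v+\int_0^t\Psi_sK_Rv\,ds+\int_0^t\Psi_sL_Rv\,dB_s .
\]
It\^o's formula on Wiener space now gives
\[
\|\Psi_tv\|^2=\|\Psi_0v\|^2+\int_0^t
\big(2\re\la\Psi_sv,\Psi_sK_Rv\ra+\|\Psi_sL_Rv\|^2\big)\,ds .
\]
So the bounded family $\Gamma_t=\Psi_t^*\Psi_t$ satisfies
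$\Gamma_t=\Gamma_0+\int_0^t\Lind(\Gamma_s)\,ds$. It follows that
$\Gamma_t=e^{t\Lind}(\Gamma_0)$.

It remains to compare $\Gamma_0$ with $Q^*Q$. Put $w(r)=\int_r^Rv(\xi)\,d\xi$.
Then $Qv(\eta)=i\beta^{-1}w(\eta/q)$ for $R<\eta<qR$, and $Qv$ vanishes
elsewhere. Thus
\[ \|Qv\|^2=\frac q{\beta^2}\int_{R/q}^R|w(r)|^2\,dr . \]
On the other hand, integration by parts gives
\[
\Psi_0v=\Big(\int_{R/q}^R\hat g(\xi)v(\xi)\,d\xi\Big)\Omega
=\Big(\int_{R/q}^R\hat g'(r)w(r)\,dr\Big)\Omega .
\]
By the Cauchy--Schwarz inequality $\Gamma_0\leq C_gQ^*Q$. Positivity of
$e^{t\Lind}$ and \eqref{loss} yield, for every $T<\infty$,
\[
\int_0^T\Gamma_t\,dt\leq-C_g\int_0^Te^{t\Lind}(\Lind(I))\,dt
=C_g\big(I-e^{T\Lind}(I)\big)\leq C_gI . \qedhere
\]
\end{proof}

Summing this estimate over frequency bands gives the main result of the section.

\begin{thm}\label{positive}
Let $\beta>0$ and $f(x)=\int_1^2e^{i\xi x}\,d\xi$. Then, with norms taken in
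$L^2(\bp_0)$,
\[
\int_0^\infty\|\Pi_0f(X_t)\|^2\,dt<\infty
\qquad\text{and}\qquad
\int_0^\infty\|f(X_t)\|^2\,dt=\infty .
\]
Consequently there is no $T>0$ for which $\bp_0$ has the CRP on $[0,T]$.
\end{thm}

\begin{proof}
Put $p=\sqrt q$. Choose a Schwartz function $g_0$ whose transform equals $1$ on
$[-1,1]$ and vanishes outside $]-p,p[$. Let $g_j(x)=p^jg_0(p^jx)$, so that
$\hat g_j(\xi)=\hat g_0(p^{-j}\xi)$, and set
\[ U_j(t)=\int g_j(x)\,V_t^xf\,dx,\qquad j\geq-1 . \]
As $\hat g_{-1}$ vanishes on $[1,\infty[$, Lemma~\ref{spectrum} gives
$U_{-1}(t)=0$. As $\int g_0=1$, Proposition~\ref{approx}(b) shows that
$U_j(t)\to V_t^0f$ weakly when $j\to\infty$. Therefore
\[
\|\Pi_0f(X_t)\|=\|V_t^0f\|\leq\sum_{j\geq0}\|U_j(t)-U_{j-1}(t)\| .
\]
The function $g=g_j-g_{j-1}$ satisfies the hypothesis of Lemma~\ref{flux} with
$R=p^{j+1}$. A change of variable shows that $C_g=Cp^{-j}$, with $C$ independent
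of $j$. Since $f=f_v$ for the unit vector $v=1_{[1,2]}$, Minkowski's inequality
gives
\[
\Big(\int_0^\infty\|\Pi_0f(X_t)\|^2\,dt\Big)^{1/2}
\leq\sum_{j\geq0}\sqrt{Cp^{-j}}<\infty .
\]

For the second integral choose a $C^2$-function $F$ with $F(x)\geq|x|$ everywhere
and $F(x)=|x|$ for $|x|\geq1$. Then $DF$ and $AF$ are bounded. As $q>1$,
\eqref{DA} shows that $AF$ vanishes outside $[-1,1]$. By scaling and \eqref{ito},
\[
\sqrt T\;\be_0|X_1|\leq\be_0[F(X_T)]
\leq F(0)+\|AF\|_\infty\int_0^T\bp_0(|X_t|\leq1)\,dt .
\]
The left side is unbounded in $T$, because $\be_0[X_1^2]=1$. On $[-1,1]$ we have
$|f(x)|=|2\sin(x/2)/x|\geq1/2$, so the second integral diverges.

Hence $f(X_t)\notin\Chaos^0$ for some $t>0$, and the CRP fails on $[0,t]$. Scaling
preserves $\bp_0$ and the linear span of the variables $X_J$. So the CRP fails on
every interval $[0,T]$.
\end{proof}

\section{The classification theorem}

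It remains to locate, for $\beta>0$ and $x\neq0$, the time at which the CRP is
lost. This turns out to be the infimum of the times by which the origin can have
been reached. For a positive starting point let $\tau=\inf\{t:X_t\leq0\}$. Jumps
multiply $X$ by $q>0$, so $X_\tau=0$ whenever $\tau$ is finite.

\begin{lemma}\label{hit}
Let $\beta>0$, $x>0$ and $T>\beta x^2/2$. Then $\bp_x(\tau<T)>0$.
\end{lemma}

\begin{proof}
Suppose that $\bp_1(\tau<\infty)=0$. Scaling gives $\bp_y(X_1\geq0)=1$ for all
$y>0$. By Proposition~\ref{approx}(b) the same holds for $y=0$. This is
impossible, as under $\bp_0$ the variable $X_1$ has mean $0$ and variance $1$. So
there is $S<\infty$ with $\bp_1(\tau\leq S)>0$, and then
$\bp_a(\tau\leq a^2S)>0$ for every $a>0$.

Let $0<a<x$ and $t_a=\beta(x^2-a^2)/2$. By \eqref{lower}, $|X|\geq a$ on
$[0,t_a]$. By Proposition~\ref{away} the event $[X]_{t_a}=0$ has positive
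probability, and on it $X_{t_a}=a$ by \eqref{path}. The Markov property gives
$\bp_x(\tau\leq t_a+a^2S)>0$. For small $a$ we have $t_a+a^2S<T$.
\end{proof}

We can now prove the main theorem of the paper.

\begin{thm}\label{main}
Let $\beta,x\in\br$ and $0<T\leq\infty$. Then the following are equivalent:

{\rm (i)} the Az\'ema martingale with parameter $\beta$, started at $x$, has the
chaotic representation property on $[0,T]$;

{\rm (ii)} the completely positive maps $k_t^x$ are *-homomorphisms for all
finite $t\leq T$;

{\rm (iii)} $\beta\leq0$, or $T\leq\beta x^2/2$.

\noindent
In particular, whatever its starting point, the martingale has the chaotic
representation property on $\br_+$ if and only if $\beta\leq0$.
\end{thm}

\begin{proof}
For $\beta=0$ the isometry $I_x$ is unitary and all three statements hold. Let
$\beta\neq0$. Then (i) and (ii) are equivalent by Proposition~\ref{cocycle}(c).

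Assume (iii). For $-2\leq\beta<0$ statement (i) is \'Emery's theorem
(\cite{Em1}), and for $\beta<-2$ it is Theorem~\ref{negative}. If $\beta>0$ and
$T\leq\beta x^2/2$, then \eqref{lower} and Proposition~\ref{away} give
$L^2(\Gil_t)\subset\Chaos^x$ for all $t<T$. The union of these spaces is dense in
$L^2(\Gil_T)$, so (i) holds.

Assume now that $\beta>0$ and $T>\beta x^2/2$. We show that (i) fails, and for
this we may take $T$ finite. By Theorem~\ref{positive} and symmetry we may also
take $x>0$. By Lemma~\ref{hit} there is $\delta>0$ with
$\bp_x(\tau\leq T-\delta)>0$. The projection $\Pi_0$ leaves $L^2(\Gil_\delta)$
invariant. So Theorem~\ref{positive} provides a Borel function $G$ of the path on
$[0,\delta]$ which is nonzero in $L^2(\bp_0)$ and orthogonal to $\Chaos^0$. Put
\[ X'=X_{\tau+\cdot},\qquad F=1_{\{\tau\leq T-\delta\}}\,G(X'). \]
On $\{\tau<\infty\}$ the conditional law of $X'$ given $\Gil_\tau$ is $\bp_0$.
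Hence $F$ is a nonzero element of $L^2(\Gil_T,\bp_x)$. On the same event each
increment splits as
\[
X_t-X_s=(X_{t\wedge\tau}-X_{s\wedge\tau})+(X'_{(t-\tau)^+}-X'_{(s-\tau)^+}).
\]
Thus each $X_J$ is a finite linear combination of products $X'_{J'}$, in which
both the coefficients and the families $J'$ of disjoint intervals are
$\Gil_\tau$-measurable. As $G$ is orthogonal to $\Chaos^0$, it follows that
$\be_x[X_JF\,|\,\Gil_\tau]=0$. So $F$ is orthogonal to $\Chaos^x$, and (i) fails.
\end{proof}

\begin{remarks}
The theorem covers every structure equation
$d[X]_t=dt+(\gamma+\beta X_{t-})\,dX_t$ with constant coefficients and
$\beta\neq0$, since $X+\gamma/\beta$ is then an Az\'ema martingale. The solution
started at $x$ has the CRP on $[0,T]$ exactly when $\beta<0$ or
$2\beta T\leq(\gamma+\beta x)^2$.

The relations \eqref{relations} hold for every $\beta$, and the approximating
walks $f\mapsto f(M_n(x))$ are always *-homomorphic. For $\beta>0$ the Az\'ema
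cocycle is nevertheless not *-homomorphic. For $\beta<-2$ it is, although the
variables $X_t$ are then unbounded too.
\end{remarks}

\end{document}
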